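\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\eps}{\varepsilon}

\title{Approximating Degree-Bounded Connected Subgraphs\\ Within a Subpolynomial Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Algorithms for network design with degree constraints are usually allowed to exceed the constraints a little. Much less is known when the constraints must hold exactly and the task is to connect as much as possible. The basic example is \textsc{Maximum Degree-Bounded Connected Subgraph}, problem GT26 of Garey and Johnson: find a heaviest connected subgraph of maximum degree at most $d$. Its vertex-counting version for $d=3$ is \textsc{Maximum Binary Tree}. For every fixed $d\ge 3$, the best known approximation ratios were $\Oh(n/\log n)$ without weights and $\Oh(n)$ with weights, while the known lower bounds were subpolynomial.

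We determine the approximability of these problems up to a factor $\log\log\log n$ in the exponent. Our main result is a deterministic polynomial-time algorithm with ratio $n^{\Oh(\log\log\log n/\log\log n)}$. It works for arbitrary degree bounds of at least three and never violates them. Without weights, it finds a solution of size $\mathrm{OPT}^{1-o(1)}$. Conversely, for every fixed $d\geq 3$ there is $c>0$ such that ratio $n^{c/\log\log n}$ is impossible, unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$.
\end{abstract}

\section{Introduction}

A recurring theme in approximation algorithms is that degree constraints become tractable once they may be violated. If a graph has a spanning tree of maximum degree $d$, then one of maximum degree $d+1$ can be found in polynomial time~\cite{FR94}, even at no extra cost~\cite{SL15}. But \emph{a small violation can be very expensive to repair}. Suppose that $d=3$ and the algorithm returns a complete ternary tree on $n$ vertices. Every subtree of maximum degree three in this tree has only $\Oh(n^{\log_3 2})$ vertices. Matters are worse when the optimal tree is not spanning, because then we do not even know which vertices to connect.

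The problem of connecting as much as possible under strict degree bounds appears in the book of Garey and Johnson~\cite[GT26]{GJ79}. In \textsc{Maximum Degree-Bounded Connected Subgraph} (\textsc{MDBCS}), we are given an undirected graph with nonnegative edge weights and an integer $d$. We seek a connected subgraph of maximum degree at most $d$ and of largest weight. If we count vertices instead, the solution may be taken to be a tree, and for $d=3$ we obtain \textsc{Maximum Binary Tree}. The approximability of these problems was studied by Amini et al.~\cite{APPSS12} and by Chandrasekaran et al.~\cite{CGIKLZ21}. Their algorithms guarantee only logarithmically many vertices, while their lower bounds do not exclude even ratio $n^{0.01}$.

\begin{center}
\fbox{\parbox{0.86\textwidth}{Is the best polynomial-time approximation ratio for these problems, with $d\ge3$, almost linear, a smaller power of $n$, or subpolynomial?}}
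\end{center}

\subparagraph{Our results.}
We show that it is subpolynomial. Our algorithms allow each vertex $v$ to have its own integer bound $b(v)\ge 3$, given in the input. A subgraph is \emph{feasible} if each of its vertices $v$ has degree at most $b(v)$ in it. The main result concerns trees that contain many vertices of a given set $R$ of \emph{terminals}.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
Let $\mu\ge 32$ be an integer and let $\eps=(14+3\log\mu)/\mu$. Given an $n$-vertex graph $G$, bounds $b\ge3$ and a set $R\subseteq V(G)$, one can find, in deterministic time $2^{\Oh(\mu 2^\mu)}n^{\Oh(1)}$, a feasible tree with at least $\frac12 k^{1-\eps}$ terminals, where $k$ is the largest number of terminals in a feasible tree.
\end{restatable}

The exponent of $n$ in the running time is an absolute constant. Thus for $\mu=\max\{32,\lfloor\frac12\log\log n\rfloor\}$ the time is polynomial, and
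\[
\eps=\Oh\!\left(\frac{\log\log\log n}{\log\log n}\right).
\]
With $R=V(G)$ and $b\equiv3$, we get a binary tree on $\mathrm{OPT}^{1-o(1)}$ vertices. Edge weights can be handled as well.

\begin{restatable}{theorem}{thmweighted}\label{thm:weighted}
With $\mu$, $\eps$ and the running time as in Theorem~\ref{thm:main}, given nonnegative edge weights and bounds $b\ge 3$, one can find a connected feasible subgraph of weight at least $\frac{\eps}{500}K^{-\eps}\,\mathrm{OPT}$, where $K\ge 1$ is the number of edges of an optimal solution. In particular, \textsc{MDBCS} with $d\ge3$ has a polynomial-time $n^{\Oh(\log\log\log n/\log\log n)}$-approximation, even if $d$ is part of the input.
\end{restatable}

This ratio is close to the best possible. Recall that $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{N^\delta})$.

\begin{restatable}{theorem}{thmhard}\label{thm:hard}
Fix $d\ge3$, and consider maximizing either the number of vertices or the number of edges of a connected subgraph of maximum degree at most $d$.
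\begin{enumerate}
\item Unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, there is $c>0$ such that no polynomial-time algorithm has ratio $n^{c/\log\log n}$.
\item Unless $\mathrm{NP}$ has quasi-polynomial-time algorithms, no quasi-polynomial-time algorithm has ratio $2^{\log^{1-\delta}n}$, for any fixed $\delta\in(0,1)$.
\end{enumerate}
\end{restatable}

So, under the first assumption, the best ratio is $n^{1/(\log\log n)^{1-o(1)}}$. This assumption is not affected by the recently announced refutations of the Exponential Time Hypothesis. It follows from the Satisfiability Hypothesis, which remains open~\cite{MIT26}.

Our algorithms need $b\ge3$, since they rely on every vertex of degree two having room for another edge. They say nothing about $d=2$, which is essentially \textsc{Longest Path}.

\subparagraph{Related work.}
Amini, Peleg, P\'erennes, Sau, and Saurabh~\cite{APPSS12} proved that \textsc{MDBCS} has no constant-factor approximation for any fixed $d\ge2$, unless $\mathrm P=\mathrm{NP}$. They obtained ratio $\min\{n/2,|E|/d\}$ with weights and $\min\{|E|/\log n,\,nd/(2\log n)\}$ without weights. Chandrasekaran, Grigorescu, Istrate, Kulkarni, Lin, and Zhu~\cite{CGIKLZ21} observed that color coding~\cite{AYZ95} gives ratio $\Oh(n/\log n)$ for \textsc{Maximum Binary Tree}. To our knowledge, no ratio $n^{1-\Omega(1)}$ was known for any fixed $d\ge3$.

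For undirected graphs, Chandrasekaran et al.\ excluded ratio $2^{\log^{\alpha}n}$ for every $\alpha<\log_32\approx0.63$, unless NP has quasi-polynomial-time algorithms. Theorem~\ref{thm:hard} extends this to every $\alpha<1$. They proved a lower bound of the form $n^{\Omega(1/\log\log n)}$ for directed acyclic graphs. These results, and ours, follow the self-improvement method of Karger, Motwani, and Ramkumar~\cite{KMR97} for \textsc{Longest Path}. For that problem, Gabow and Nie~\cite{GN08} find a path of length $2^{\Omega(\sqrt{\log \mathrm{OPT}})}$.

Two related problems drop one of our requirements. If connectivity is not required, a heaviest feasible forest can be approximated within $8/5$, as shown by Thiery, Traub, and Widmer~\cite{TTW26}. Kortsarz and Nutov~\cite{KN19} fix the number of terminals and approximate the maximum degree.

\subparagraph{Paper structure.}
We sketch the arguments in Section~\ref{sec:overview} and collect two auxiliary facts in Section~\ref{sec:prelim}. Section~\ref{sec:exact} develops an exact algorithm for few terminals. It is the subroutine behind Theorems~\ref{thm:main} and~\ref{thm:weighted}, which are proved in Section~\ref{sec:approx}. The lower bound is in Section~\ref{sec:hard}, and open problems are in Section~\ref{sec:concl}.

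\section{Overview of the proofs}\label{sec:overview}

The algorithm repeatedly replaces groups of at least $M=2^\mu$ terminals by single terminals. Each round loses a factor polylogarithmic in the group size, and there are at most $\log n/\log M$ rounds. This gives ratio $n^{\Oh(\log\log M/\log M)}$, so we want $M$ to be as large as possible. The following theorem lets us take $M$ to be a power of $\log n$.

\begin{restatable}{theorem}{thmexact}\label{thm:exact}
Given a graph $G$, bounds $b\ge3$ and a set $U$ of $m\ge3$ vertices, one can in deterministic time $2^{\Oh(m\log m)}n^{\Oh(1)}$ find a feasible tree in which all vertices of $U$ are leaves, or report that there is none.
\end{restatable}

\subsection{Approximating large trees}

One round packs disjoint feasible trees with at least $M$ terminals each, picks one new terminal from each tree, and solves the new instance recursively. It then expands the solution by the packed trees. A scheme of compressing solved parts and expanding them afterwards is used by Fomin, Golovach, Sagunov, and Simonov~\cite{FGSS23} for long paths above the minimum degree. Their parts are cut off by two vertices. Ours are not cut off at all, and a solution may cross them in any manner. This raises two difficulties.

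The first is that the union of the recursive solution with the packed trees need not be feasible. We show that if a feasible tree merely \emph{meets} $t$ disjoint feasible trees with $\ell$ terminals each, then their union contains a feasible tree with $t\ell/18$ terminals (Lemma~\ref{lem:merge}).

The second is that the unknown optimal tree must meet many of the packed trees. A maximal packing does not ensure this. We use local search, in which, as in~\cite{FR94}, only vertices that have reached their bounds are obstacles. The \emph{price} of such a vertex is the number of terminals that we must give up to free one of its edges. At a local optimum, each part of the optimal tree that hangs from a packed vertex has at most twice as many terminals as the price of that vertex. The prices in a tree with $r$ terminals add up to $\Oh(r\log r)$. Hence the packed trees that the optimum meets account for all its terminals, up to a logarithmic factor (Lemma~\ref{lem:pack}).

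\subsection{Finding trees with prescribed leaves}

The proof of Theorem~\ref{thm:exact} follows the strategy of Robertson and Seymour~\cite{RS95} of deleting irrelevant parts until the treewidth is small. Here treewidth $\Oh(m)$ is already enough. If it is larger, we find a terminal-free region whose neighbors can all be joined by disjoint paths to a single path inside the region. Together these paths form a tree of maximum degree three. This tree can replace whatever a solution does in the region, so all other edges there are irrelevant.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two. A comparison or addition of weights counts as one step.

\subparagraph{Graphs.}
Graphs are finite, simple and, unless stated otherwise, undirected. Disjoint subgraphs have no common vertex, and two subgraphs \emph{meet} if they have one. For $D\subseteq V(G)$, the set $N(D)$ consists of the vertices outside $D$ that have a neighbor in $D$. A vertex $v$ is \emph{full} in a feasible subgraph $F$ if $\deg_F(v)=b(v)$. We write $r(F)=|V(F)\cap R|$, and $\opt(R)$ is the maximum of $r(T)$ over feasible trees $T$. For a tree $T$ and a nonempty set $Z\subseteq V(T)$, let $T\langle Z\rangle$ be the smallest subtree of $T$ containing $Z$.

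\begin{lemma}\label{lem:prune}
Let $T'=T\langle Z\rangle$. Then $T'$ has at most $|Z|$ vertices of degree at least three, at least half of the vertices of $Z$ have degree at most two in $T'$, and $\sum_{z\in Z}\deg_{T'}(z)\le2|Z|$.
\end{lemma}

\begin{proof}
Assume $|Z|\ge2$, as otherwise $T'$ is a single vertex. All leaves of $T'$ lie in $Z$, and a tree has more leaves than vertices of degree at least three. This gives the first two statements. For the third, $\sum_{v}(\deg_{T'}(v)-2)=-2$, and the terms with $v\notin Z$ are nonnegative.
\end{proof}

Call a set $W\subseteq V(G)$ \emph{$p$-linked} if, for every set $X$ of at most $p$ vertices, some component of $G-X$ contains more than half of $W$. The next lemma is the treewidth approximation of Robertson and Seymour~\cite{RS95}, see also~\cite[Chapter~7]{CFK15}. We recall the proof because we need the set $W$ on which it stops.

\begin{lemma}\label{lem:tw}
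Given $G$ and $p\ge1$, one can find in time $2^{\Oh(p)}n^{\Oh(1)}$ a tree decomposition of width at most $4p$ or a $p$-linked set.
\end{lemma}

\begin{proof}
Given $D$ with $|N(D)|\le3p$, we decompose $G[D\cup N(D)]$ so that the root bag contains $N(D)$. We start with $D=V(G)$. If $|D\cup N(D)|\le3p+1$, one bag suffices. Otherwise extend $N(D)$ by vertices of $D$ to a set $W$ of size $3p+1$. For every partition $W=W_0\cup W_1\cup W_2$ with $|W_1|,|W_2|\le2p$, use a minimum cut to look for a set $X$ with $|X|\le p$ and $X\cap W=W_0$ that separates $W_1$ from $W_2$ in $G$.

If such a set is found, take $W\cup(X\cap D)$ as the root bag and recurse on the components of $G[D\setminus(W\cup X)]$. Each lies in one component of $G-X$, so it has at most $p+2p$ neighbors. Every call uses up a vertex of $D$, so there are at most $n$ calls.

If none is found, then $W$ is $p$-linked. Indeed, suppose $|X|\le p$ and every component of $G-X$ has at most $|W|/2$ vertices of $W$. Then the components can be divided into two groups, each with at most $2|W|/3<2p+1$ vertices of $W$, and the search would have succeeded.
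\end{proof}

\section{Finding trees with prescribed leaves}\label{sec:exact}

This section gives the exact algorithm and the form in which we use it.

\thmexact*

We call a tree as in the theorem a \emph{$U$-tree}. We first show how to shrink a graph of large treewidth.

\subsection{Irrelevant edges}

\begin{lemma}\label{lem:irrelevant}
Given a $2m$-linked set $W$, one can find in polynomial time a nonempty set $E'$ of edges such that $G-E'$ has a $U$-tree if $G$ has one.
\end{lemma}

\begin{proof}
Call a vertex set \emph{big} if it induces a connected subgraph and contains more than half of $W$. Any two big sets intersect. For $|X|\le2m$, let $\beta(X)$ be the vertex set of the big component of $G-X$. If $X\subseteq X'$ and $|X'|\le 2m$, then $\beta(X')\subseteq\beta(X)$. A \emph{region} is a big set $D$ with $D\cap U=\emptyset$ and $|N(D)|\le m$. Every region satisfies $D=\beta(N(D))$, and $\beta(U)$ is a region.

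\begin{claim}
In polynomial time one can find a region $D$, a path $P$ in $G[D]$, and $|Y|$ disjoint paths from $Y=N(D)$ to $V(P)$ in $G[D\cup Y]$.
\end{claim}

\begin{proof}[Proof of the claim]
We adapt the construction of a path that meets all members of a bramble~\cite{BBR07}. Start with $D=\beta(U)$. For the current region we keep a path $P$ in $G[D]$ and a big set $B\subseteq D$ such that $V(P)\cap B=\{z\}$ for an end $z$ of $P$. Initially $P$ is a single vertex and $B=D$.

By Menger's theorem, we find either the desired paths or a set $X$ with $|X|<|Y|$ that meets all paths from $Y$ to $V(P)$ in $G[D\cup Y]$. In the latter case let $B'=\beta(X\cup Y)\subseteq D$.

Suppose that $B'$ meets $P$. Then no vertex of $Y\setminus X$ has a neighbor in $B'$, as this would give a path from $Y$ to $V(P)$ avoiding $X$. Hence $N(B')\subseteq X$. So $B'$ is a region with fewer neighbors than $D$, and we restart with $D:=B'$.

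Suppose that $B'$ misses $P$. Since $B\cap B'\ne\emptyset$, we can extend $P$ by a shortest path in $G[B]$ from $z$ to $B'$. The result is a longer path that meets $B'$ only in its new end. We continue with $B:=B'$.

There are at most $m$ restarts, and at most $n$ extensions for each region.
\end{proof}

Stop each of the $|Y|$ paths at its first vertex on $P$, and let $C$ be their union with $P$. Then $C$ is a tree of maximum degree at most three, and each vertex of $Y$ is a leaf of $C$. Let $E'$ consist of all edges that have an end in $D$ and are not in $C$.

If $E'$ were empty, then $G[D]$ would be a tree. It would have a vertex $x$ such that every component of $G[D]-x$ contains at most half of $W\cap D$. This is impossible, since $\beta(Y\cup\{x\})\subseteq D\setminus\{x\}$.

Now let $T$ be a $U$-tree in $G$. If $T$ misses $D$, it survives in $G-E'$. Otherwise let $Y_T$ be the set of vertices of $Y$ that are joined to $D$ by an edge of $T$. Every component of $T-D$ contains a vertex of $Y_T$. Therefore
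\[
(T-D)\ \cup\ \bigl(C-(Y\setminus Y_T)\bigr)
\]
is a connected subgraph of $G-E'$ containing $U$. Its vertices in $D$ have degree at most three. Each vertex of $Y_T$ has lost at least one edge and gained exactly one, and the other degrees are as in $T$. So any spanning tree of this subgraph is a $U$-tree.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Apply Lemma~\ref{lem:tw} with $p=2m$. As long as it returns a $2m$-linked set, delete the edges given by Lemma~\ref{lem:irrelevant} and repeat. After at most $|E(G)|$ deletions we have a tree decomposition of width at most $8m$.

If $T$ is a $U$-tree, then so is $T\langle U\rangle$, and the latter has maximum degree at most $m$. So we may replace $b(v)$ by $\min\{b(v),m\}$ for $v\notin U$, and by $1$ for $v\in U$. Now run the standard dynamic program for \textsc{Steiner Tree}~\cite[Chapter~7]{CFK15}, extended by degrees. A state records which vertices of the bag the partial solution uses, how they are partitioned into its components, and their degrees in it. States that violate a bound are discarded. There are $m^{\Oh(m)}$ states per bag, which gives the running time.
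\end{proof}

We need a version in which the terminals are chosen from a large set. For $A\subseteq V(G)$, a feasible tree is \emph{$A$-rooted} if it contains a vertex of $A$ that is not full in it. Every feasible tree is $V(G)$-rooted.

\begin{corollary}\label{cor:search}
Given $G$, $b\ge 3$, sets $A,R\subseteq V(G)$ and $m\ge1$, one can in time $2^{\Oh(m\log m)}n^{\Oh(1)}$ either find an $A$-rooted tree with at least $m$ terminals, or correctly report that every $A$-rooted tree has at most $2m-2$ terminals.
\end{corollary}

\begin{proof}
For each $x\in R$ add a vertex $x'$ adjacent to $x$. Add a vertex $u_0$ adjacent to all of $A$, and vertices $u_1,\dots,u_{2m}$ adjacent to all the vertices $x'$. Give the new vertices bound three, and apply Theorem~\ref{thm:exact} to $U=\{u_0,\dots,u_{2m}\}$.

Suppose it finds a $U$-tree $T$. The tree $T-U$ contains the neighbor $a\in A$ of $u_0$. So every $x'$ in $T$ is joined in $T$ to $x$, and hence to at most two of $u_1,\dots,u_{2m}$. Thus $T$ has at least $m$ terminals. Deleting all new vertices leaves a feasible tree in which $a$ is not full.

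Conversely, take an $A$-rooted tree with at least $2m-1$ terminals. Attach $u_0$ to a non-full vertex of $A$, and pass to the smallest subtree containing $u_0$ and these terminals. All its leaves except $u_0$ are terminals, and the leaves outnumber the vertices of degree at least three by at least two. Hence at least $m$ terminals have degree at most two. Attach $x'$ to $m$ such terminals $x$, and attach two of $u_1,\dots,u_{2m}$ to each $x'$. This is a $U$-tree.
\end{proof}

\section{Approximation for trees and connected subgraphs}\label{sec:approx}

We now prove the main result.

\thmmain*

We first show how to expand a solution by packed trees, and then how to choose the packing. The last subsection derives Theorem~\ref{thm:weighted}.

\subsection{Merging trees}

\begin{lemma}\label{lem:merge}
Let $S\subseteq V(G)$, and let $P_1,\dots,P_t$ be disjoint feasible trees, each containing at least $\ell$ vertices of $S$, where $t,\ell\ge1$ are integers. Given a feasible tree $T$ that meets every $P_i$, one can find in polynomial time a feasible tree with at least $t\ell/18$ vertices of $S$.
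\end{lemma}

\begin{proof}
Shrink $S$ so that it consists of exactly $\ell$ vertices of each $P_i$. Pick one vertex of $T$ in each $P_i$, and replace $T$ by the smallest subtree containing the picked vertices. By Lemma~\ref{lem:prune}, $T$ now has at most $t$ vertices of degree at least three.

Each component of $P_i-V(T)$ is joined to a vertex of $T$ by an edge of $P_i$. Fix one such edge and \emph{assign} the component to its end in $T$. For $v\in V(T)$, let $g(v)$ be the number of vertices of $S$ in $\{v\}$ and in the components assigned to $v$. Since $v$ lies in at most one $P_i$, it is assigned at most $b(v)$ components, and $g(v)\le\ell$. Moreover, $\sum_vg(v)=t\ell$.

Let $T'$ be any subtree of $T$. At each $v\in V(T')$ with $\deg_{T'}(v)\le2$, attach by their fixed edges the $b(v)-2$ assigned components with the most vertices of $S$, or all of them if there are fewer. The result is a feasible tree. As $b(v)-2\ge b(v)/3$, the number of its vertices in $S$ is at least
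\begin{equation}\label{eq:third}
\frac13\sum_{v\in V(T'),\ \deg_{T'}(v)\le2}g(v).
\end{equation}

Let $Z=\{v: g(v)>\ell/2\}$. If $|Z|\le2t/3$, take $T'=T$. The vertices of degree at least three contribute at most $t\ell/2+|Z|\ell/2\le5t\ell/6$ to $\sum_v g(v)$, so \eqref{eq:third} is at least $t\ell/18$. If $|Z|>2t/3$, take $T'=T\langle Z\rangle$. By Lemma~\ref{lem:prune}, \eqref{eq:third} is at least $\frac13\cdot\frac{|Z|}2\cdot\frac\ell2\ge t\ell/18$.
\end{proof}

\subsection{Packing trees by local search}

Let $F$ be a feasible forest, and let $v$ be a vertex of a component $P$ of $F$. The \emph{branches} at $v$ are the components of $P-v$. If $v$ is full in $F$, its \emph{price} $\pi(v)$ is the smallest number of terminals in a branch at $v$. Otherwise $\pi(v)=0$. We bound the prices by the heavy-light argument of Sleator and Tarjan~\cite{ST83}.

\begin{lemma}\label{lem:price}
If $r(P)\ge1$, then $\sum_{v\in V(P)}b(v)\pi(v)\le3\,r(P)\log r(P)$.
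\end{lemma}

\begin{proof}
Root $P$ arbitrarily, and let $r_u$ be the number of terminals in the subtree rooted at $u$. For each vertex with children, call one child $u$ with the largest $r_u$ \emph{heavy} and the other children \emph{light}. A full vertex $v$ has at least $b(v)-2\ge b(v)/3$ light children, and the subtree of each is a branch at $v$. Hence
\[
\sum_v b(v)\pi(v)\le3\sum_{u\text{ light}}r_u .
\]
If $u$ is a light child of $v$, then $r_v\ge2r_u$. So every terminal lies in the subtrees of at most $\log r(P)$ light vertices, and the last sum is at most $r(P)\log r(P)$.
\end{proof}

\begin{lemma}\label{lem:pack}
For $M\ge2$, one can find in time $2^{\Oh(M\log M)}n^{\Oh(1)}$ a possibly empty feasible forest $F$ with the following properties. Every component of $F$ has at least $M$ terminals, and every feasible tree $T$ with $r(T)\ge2M$ satisfies
\[
r(T)\le7\sum_{P}r(P)\log r(P),
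\]
where the sum is over the components $P$ of $F$ that meet $T$.
\end{lemma}

\begin{proof}
Start with the empty forest and apply the following steps until none of them succeeds. Both run the algorithm of Corollary~\ref{cor:search} in $G-V(F)$.
\begin{description}
\item[Addition.] Run it with $A=V(G)\setminus V(F)$ and $m=M$. If it finds a tree, add this tree to $F$ as a new component.
\item[Exchange at $v\in V(F)$, where $\pi(v)<M$.] Run it with $A=N(v)\setminus V(F)$ and $m=\pi(v)+1$. Suppose it finds a tree $Q$. If $v$ is full, delete from $F$ a branch at $v$ with $\pi(v)$ terminals. Then add $Q$ and an edge from $v$ to a non-full vertex of $Q$ in $A$.
\end{description}
Each successful step keeps $F$ a feasible forest with at least $M$ terminals per component, and increases $r(F)$. So the algorithm of Corollary~\ref{cor:search} is called $\Oh(n^2)$ times, always with $m\le M$.

For the final forest, the following holds in $G-V(F)$.
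\begin{enumerate}
\item[(a)] Every feasible tree has at most $2M-2$ terminals.
\item[(b)] For each $v\in V(F)$, every $(N(v)\setminus V(F))$-rooted tree has at most $2\pi(v)$ terminals.
\end{enumerate}
Here (a) holds because addition fails. Statement (b) holds for $\pi(v)<M$ because the exchange at $v$ fails, and for $\pi(v)\ge M$ it follows from (a).

Let $T$ be a feasible tree with $r(T)\ge2M$. By (a), $T$ meets $F$. So every component $Q$ of $T-V(F)$ is joined by an edge of $T$ to some $v\in V(T)\cap V(F)$. The end of this edge in $Q$ is not full in $Q$, and (b) gives $r(Q)\le2\pi(v)$. At most $b(v)$ components are joined to the same $v$. Summing over the components $P$ of $F$ that meet $T$ and using Lemma~\ref{lem:price}, we get
\[
r(T)\le\sum_P\Bigl(r(P)+\sum_{v\in V(P)}2b(v)\pi(v)\Bigr)\le7\sum_Pr(P)\log r(P).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
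Let $M=2^\mu$, and assume $R\neq\emptyset$. We run the following procedure. The graph and the bounds are the same in all calls.

\begin{center}
\fbox{\parbox{0.93\textwidth}{
\texttt{large\_tree}$(R)$
\begin{enumerate}
\item Run the algorithm of Corollary~\ref{cor:search} with $A=V(G)$ for $m=1,\dots,M$. Each tree found is a candidate.
\item Compute the forest $F$ of Lemma~\ref{lem:pack}. For $i\ge\mu$, let $\mathcal P_i$ be the set of its components $P$ with $2^i\le r(P)<2^{i+1}$.
\item For each nonempty $\mathcal P_i$, let $R_i$ consist of one terminal from each of its trees, and let $T_i=\texttt{large\_tree}(R_i)$. Apply Lemma~\ref{lem:merge} to $T_i$ and the trees of $\mathcal P_i$ that it meets, with $S=R$ and $\ell=2^i$. The result is a candidate.
\item Return the candidate with the most vertices of $R$.
\end{enumerate}}}
\end{center}

We have $\sum_i|R_i|\le|R|/2$. So the total size of the terminal sets at least halves from one level of the recursion to the next, and there are at most $2n$ calls. Each takes time $2^{\Oh(M\log M)}n^{\Oh(1)}$, as required.

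The function $(14+3\log x)/x$ is decreasing for $x\ge1$. Hence $\eps\le29/32$, and
\begin{equation}\label{eq:eps}
2^{\eps i}\ge2^{14}i^3\qquad\text{for all } i\ge\mu .
\end{equation}
We prove by induction on $|R|$ that the output has at least $\frac12k^{1-\eps}$ terminals, where $k=\opt(R)$. If $k<2M$, then Step~1 finds a tree for $m=\lceil k/2\rceil$, because $2m-2<k$. This tree suffices.

Let $k\ge2M$, let $T$ be an optimal tree, and let $t_i$ be the number of trees of $\mathcal P_i$ that meet $T$. Lemma~\ref{lem:pack} gives
\[
k\le7\sum_{i\ge\mu}t_i\,2^{i+1}(i+1)\le28\sum_{i\ge\mu}t_i\,i\,2^i .
\]
Since $\sum_{i\ge\mu}i^{-2}<1$, some $i$ has $t_i\ge k/(28\,i^32^i)$. In particular, $\mathcal P_i$ is nonempty. Apply Lemma~\ref{lem:merge} to $T$ and these $t_i$ trees, with $S=R_i$ and $\ell=1$. It shows that
\[
\opt(R_i)\ge\frac{k}{504\,i^32^i}.
\]
By induction, $T_i$ contains at least $\frac12\opt(R_i)^{1-\eps}$ vertices of $R_i$, so it meets at least that many trees of $\mathcal P_i$. The number of terminals in the corresponding candidate is therefore at least
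\[
\frac{2^i}{18}\cdot\frac12\left(\frac{k}{504\,i^32^i}\right)^{1-\eps}
\ \ge\ \frac{k^{1-\eps}}2\cdot\frac{2^{\eps i}}{9072\,i^3}
\ \ge\ \frac{k^{1-\eps}}2,
\]
where the last step uses \eqref{eq:eps}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weighted}}

\thmweighted*

An edge needs room at both of its ends, so it is not enough to represent every heavy edge by a terminal. We first restrict the heavy edges to a feasible set, and then make room with the following lemma.

\begin{lemma}\label{lem:room}
Let $T$ be a feasible tree, let $\emptyset\neq Z\subseteq V(T)$, and let $1\le a(z)\le b(z)$ for $z\in Z$. Then
\[
\sum_{z\in Z}\min\{a(z),\ b(z)-\deg_{T\langle Z\rangle}(z)\}\ \ge\ \frac15\sum_{z\in Z}a(z).
\]
\end{lemma}

\begin{proof}
Let $L$ be the left side. Its terms are nonnegative. By Lemma~\ref{lem:prune}, at least half of them are at least one, so $L\ge|Z|/2$. Each term is also at least $a(z)-\deg_{T\langle Z\rangle}(z)$, so the same lemma gives $L\ge\sum_za(z)-2|Z|\ge\sum_za(z)-4L$.
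\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
First suppose that some edges are \emph{marked}, and that a connected feasible subgraph $J$ has $k\ge1$ marked edges. We show how to find one with at least $k^{1-\eps}/500$ marked edges.

Let $B$ be an inclusion-maximal set of marked edges with $\deg_B(v)\le b(v)$ for all $v$. Form $G'$ from $G$ by adding, for each $e\in B$, a vertex $x_e$ with bound three that is adjacent to both ends of $e$. The terminals are the vertices $x_e$.

\begin{claim}\label{cl:to}
$G'$ has a feasible tree with at least $k/10$ terminals.
\end{claim}

\begin{proof}[Proof of the claim]
Charge each marked edge of $J$ to an end $v$ with $\deg_B(v)=b(v)$, if it has one. Otherwise the edge is in $B$ by maximality, and we charge it to either end. Each $v\in V(J)$ is charged at most $\deg_B(v)$ times. So at least $k/2$ edges of $B$ have an end in $V(J)$.

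Assign each of these edges to such an end. Let $a(z)$ be the number assigned to $z$, and let $Z=\{z:a(z)\ge1\}$. For a spanning tree $T$ of $J$, Lemma~\ref{lem:room} lets us attach at least $k/10$ of the vertices $x_e$ to $T\langle Z\rangle$ as leaves.
\end{proof}

\begin{claim}\label{cl:from}
From a feasible tree $T$ of $G'$ with $N$ terminals, one can find in polynomial time a connected feasible subgraph of $G$ with at least $N/25$ marked edges.
\end{claim}

\begin{proof}[Proof of the claim]
If $N\le1$, one marked edge suffices. Otherwise each terminal of $T$ has degree one or two. Delete the terminals of degree one, and replace each $x_e$ of degree two by the edge $e$. This gives a feasible tree $T_0$ of $G$. If at least $N/25$ terminals had degree two, return $T_0$.

Otherwise at least $24N/25$ terminals $x_e$ are leaves of $T$. Direct each corresponding edge $e$ away from the neighbor of $x_e$ in $T$. Choose a set $B'$ of at least a quarter of these edges so that no vertex is both a head and a tail in $B'$. A random bipartition of the vertices achieves this in expectation, and the method of conditional expectations finds such a set. Then $|B'|\ge6N/25$. Adding edges of $B'$ to a subtree of $T_0$ never raises the degree of a tail above its degree in $T$, so only the heads need attention.

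If at least $N/25$ edges of $B'$ have their heads outside $T_0$, add them to $T_0$. Their heads have degree at most $\deg_B\le b$. Otherwise at least $N/5$ edges of $B'$ have their heads in $T_0$. Let $Z$ be the set of these heads, and let $a(z)$ count the edges of $B'$ with head $z$. By Lemma~\ref{lem:room}, at least $N/25$ of these edges can be added to $T_0\langle Z\rangle$. In both cases the result is connected and feasible.
\end{proof}

By Claim~\ref{cl:to}, Theorem~\ref{thm:main} and Claim~\ref{cl:from}, we obtain at least $\frac1{25}\cdot\frac12(k/10)^{1-\eps}\ge k^{1-\eps}/500$ marked edges.

For general weights, run this algorithm once for each edge weight $\tau$ in the input, marking the edges of weight at least $\tau$. Return the heaviest result, and let $\Lambda$ be its weight. Let $w_1\ge\dots\ge w_K$ be the edge weights of an optimal solution. The run with $\tau=w_j$ shows that $\Lambda\ge w_jj^{1-\eps}/500$. Hence
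\[
\mathrm{OPT}=\sum_{j=1}^Kw_j\le500\,\Lambda\sum_{j=1}^Kj^{\eps-1}\le\frac{500\,K^{\eps}}{\eps}\,\Lambda .
\]
The last statement of the theorem follows from $K\le n^2$, with $\mu=\max\{32,\lfloor\frac12\log\log n\rfloor\}$.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

It remains to prove the lower bound.

\thmhard*

As in~\cite{CGIKLZ21}, we use pendant vertices to force most of a tree to look like a path. We then replace only the pendant vertices by recursive copies of the construction. Every copy hangs on a bridge, so $h$ levels raise both the size and the gap to the power $h$, up to constant factors.

\subsection{A gap for path partitions}

We use the following theorem of Bosboom et al., restated in terms of the number of paths rather than the number of arcs.

\begin{proposition}[\cite{BDDHMY17}]\label{prop:gap}
There is $\gamma_0>0$ for which it is NP-hard to distinguish $p$-vertex digraphs that have a Hamiltonian path from those whose vertex set cannot be partitioned into fewer than $\gamma_0p$ directed paths.
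\end{proposition}

The usual reduction to undirected graphs preserves this gap.

\begin{lemma}\label{lem:gap}
There is $\gamma\in(0,1)$ for which it is NP-hard to distinguish the following cases for a $q$-vertex graph $H$ with a vertex $\rho$.
\begin{description}
\item[Yes:] $H$ has a Hamiltonian path starting at $\rho$.
\item[No:] Every partition of $V(H)$ into paths has at least $\gamma q$ paths.
\end{description}
\end{lemma}

\begin{proof}
Replace each vertex $v$ of the digraph by a path $v^-v^0v^+$, and each arc $uv$ by an edge $u^+v^-$. Add a vertex $\rho$ adjacent to all $v^-$. Then $q=3p+1\le 4p$, and a directed Hamiltonian path gives a Hamiltonian path from $\rho$.

Take a partition of $V(H)$ into $x$ paths. Deleting $\rho$ leaves at most $2x$ paths. Call $v$ \emph{broken} if $v^0$ is an end of one of them. At most $4x$ vertices are broken, and deleting their triples leaves at most $14x$ paths. Each remaining path consists of whole triples joined by edges $u^+v^-$, so it corresponds to a directed path. Adding the broken vertices as singletons partitions the digraph into at most $18x$ paths. So we can take $\gamma=\gamma_0/72$.
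\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $(H,\rho)$ be an instance of Lemma~\ref{lem:gap}. We may assume that $q$ is larger than any given constant. Let $b\equiv d$, and put
\[
s=(d-2)q,\qquad \eta=\frac{\gamma}{2d^2},\qquad \sigma=(1-\eta)s .
\]
Then $s\ge\sigma\ge q/2+1$.

Let $G_0$ be a single vertex, which is its root. To form $G_j$, take a copy of $H$. For each vertex $v$ of this copy, take $d-2$ copies of $G_{j-1}$ and join their roots to $v$. These $s$ new edges are bridges. The root of $G_j$ is $\rho$. As $|V(G_j)|=q+s|V(G_{j-1})|$, the graph $G_h$ has $n$ vertices with $s^h\le n\le3s^h$.

\textbf{Yes-instances.} By induction, $G_j$ has a feasible spanning tree whose root has degree at most $d-1$. It consists of the Hamiltonian path from $\rho$, the $s$ bridges, and such trees in the copies of $G_{j-1}$. So in $G_h$ both optima are at least $n-1\ge s^h/2$.

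\textbf{No-instances.} Let $a_j$ be the largest number of vertices of a feasible tree in $G_j$. We claim that $a_j\le q+\sigma a_{j-1}$. This bound is clear for trees inside one copy of $G_{j-1}$. Any other feasible tree $T$ meets the top copy of $H$ in a subtree $T_0$.

Let $X$ be the set of vertices of this copy at which $T$ omits at least one of the $d-2$ new bridges. Every other vertex of the copy lies in $T_0$ and has degree at most two there. Thus $T_0-X$ consists of at most $1+(d-1)|X|$ paths. Together with the vertices of $X$ as singletons, they partition $V(H)$. Hence $1+d|X|\ge\gamma q$, and $|X|\ge\gamma q/(2d)\ge\eta s$. So $T$ enters at most $\sigma$ copies of $G_{j-1}$, and it meets each in a feasible tree. The claim follows.

Since $q+2\le2\sigma$, we get $a_j+2\le\sigma(a_{j-1}+2)$, and so $a_h\le3\sigma^h$. A connected feasible subgraph has a feasible spanning tree. It therefore has at most $3\sigma^h$ vertices and at most $\frac32d\sigma^h$ edges.

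\textbf{Choice of $h$.} For either objective, the optima in the two cases differ by a factor of at least
\begin{equation}\label{eq:gap}
\frac{(1-\eta)^{-h}}{3d}\ \ge\ \frac{2^{\eta h}}{3d}.
\end{equation}
Also, $h\le\log n\le2h\log q$ for large $q$.

Suppose that ratio $n^{c/\log\log n}$ is achievable in polynomial time for every $c>0$. Fix $\theta\in(0,1)$, and take $h=\lceil q^\theta\rceil$ and $c=\eta\theta/4$. Then $\log\log n\ge\theta\log q$, so
\[
n^{c/\log\log n}\le2^{2ch/\theta}=2^{\eta h/2}.
\]
For large $q$ this is less than \eqref{eq:gap}. We can thus distinguish the cases of Lemma~\ref{lem:gap} in time $n^{\Oh(1)}=2^{\Oh(q^\theta\log q)}$. As $\theta$ is arbitrary, $\mathrm{NP}\subseteq\mathrm{SUBEXP}$.

For the second statement, take $h=\lceil(\log q)^{2/\delta}\rceil$. Then $n$ is quasi-polynomial in $q$, and $\log n\le2h^{1+\delta/2}$. Hence $\log^{1-\delta}n=o(h)$, and ratio $2^{\log^{1-\delta}n}$ is again less than \eqref{eq:gap}.
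\end{proof}

\section{Conclusion}\label{sec:concl}

For every fixed $d\ge3$, and unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$, the best polynomial-time ratio for \textsc{MDBCS} lies between $n^{\Omega(1/\log\log n)}$ and $n^{\Oh(\log\log\log n/\log\log n)}$. The same holds for \textsc{Maximum Binary Tree} in undirected graphs.

We have not closed the remaining gap. The factor $\log\log\log n$ arises because each round loses a polylogarithmic factor in the group size. Lemma~\ref{lem:price} is tight up to a constant for complete binary trees, so a constant loss seems to need a different packing algorithm. Is ratio $n^{\Oh(1/\log\log n)}$ achievable?

A second question concerns directed graphs. Lemma~\ref{lem:merge} enters a packed tree at an arbitrary vertex, which is not possible when arcs have directions. Does \textsc{Maximum Binary Tree} have a polynomial-time $n^{o(1)}$-approximation in directed acyclic graphs?

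\end{document}
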